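\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Qv}{Q_{\mathrm{val}}}
\newcommand{\Qc}{Q_{\mathrm{cmp}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
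\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Near-Optimal, Comparison-Based Method for Every Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the number of pairwise comparisons needed to minimize a convex function $f:K\to[0,1]$ to accuracy $\varepsilon$. The answer is $\min\{d/\varepsilon^2,d^2\}$ for \emph{every} convex body $K\subset\R^d$. For $\varepsilon$ below an inverse power of $\log d$, the same is true of exact function evaluations. No smoothness, Lipschitz or sparsity condition is imposed, and each comparison may be wrong with constant probability. The best previous bound for general bodies was quadratic in $d$, even with exact values and at fixed accuracy. Our method rests on the observation that, in isotropic coordinates, the gradient of any bounded convex function is compressible. We use this to build a nearly unbiased multilevel gradient estimator from compressed sensing, and we run it inside an exponential weights scheme.
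\end{abstract}

\section{Introduction}

Let $K\subset\R^d$ be a known convex body, and consider the problem
\begin{equation}\label{eq:problem}
\operatorname*{minimize}_{x\in K}\ f(x),
\end{equation}
where all we know of $f$ is that it is convex with values in $[0,1]$. This is the classical affine-invariant form of black-box convex optimization \cite{NY}. With subgradients, the center of gravity method solves it to accuracy $\varepsilon$ in $O(d\log(1/\varepsilon))$ queries. With function values, Protasov's method \cite{Protasov} takes $O(d^2\log d\log(1/\varepsilon))$ queries, the extra factor being roughly the cost of learning one gradient. We work with feedback that is weaker still.

\begin{definition}\label{def:oracle}
A \emph{comparison oracle} with advantage $\delta_0\in(0,1/2]$ takes $x,y\in K$ and returns $\calC_f(x,y)\in\{-1,+1\}$. If $f(x)\ne f(y)$ then, conditionally on the past,
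\[
\PP\big[\calC_f(x,y)=\sign(f(y)-f(x))\big]\ge \tfrac12+\delta_0 .
\]
Subject to this, its answers may depend on the queries made so far and on its own randomness. The oracle is \emph{exact} if $\delta_0=1/2$.
\end{definition}

This is the case $\kappa=1$ of the model of Jamieson, Nowak and Recht \cite{JNR}. It is motivated by settings such as human feedback, where queries cost far more than computation. Cai, McKenzie, Yin and Zhang \cite{SCOBO} showed that in this model a gradient can be treated as a signal and recovered by compressed sensing from far fewer than $d$ queries. They assumed that $\|\nabla f(x)\|_1\le\sqrt s\,\|\nabla f(x)\|_2$ at every $x$, for some $s\ll d$. Their work raises the question of which convex problems allow such a saving.

We show that all of them do. In suitable coordinates, the gradient that the optimizer needs always lies in a set of logarithmic Gaussian width. As a result, \eqref{eq:problem} can be solved with $\tilde O(d/\varepsilon^2)$ comparisons on any body. We also prove a matching lower bound for each individual body.

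The remainder of this section fixes notation, discusses earlier work and summarizes the results. Section~\ref{sec:prelim} collects tools. Section~\ref{sec:est} constructs the gradient estimator, Section~\ref{sec:ew} describes the descent scheme, and Section~\ref{sec:alg} combines them to prove the upper bound. Section~\ref{sec:lower} proves the lower bound and Section~\ref{sec:concl} concludes. Two proofs are deferred to Appendix~\ref{sec:app}.

\subsection{Assumptions and notation}

Throughout, $d\ge2$ and $0<\varepsilon\le1/2$. A convex body is a compact convex set with nonempty interior. It need not be symmetric.

\begin{definition}
Let $\calF(K)$ be the set of continuous convex functions $f:K\to[0,1]$. Write $f^\star=\min_Kf$, and call $x\in K$ \emph{$\varepsilon$-optimal} if $f(x)\le f^\star+\varepsilon$. Let $\Qc(K,\varepsilon,\delta_0)$ be the smallest query budget with which a randomized algorithm finds an $\varepsilon$-optimal point with probability at least $2/3$, for every $f\in\calF(K)$ and every comparison oracle with advantage $\delta_0$. Define $\Qv(K,\varepsilon)$ in the same way for an oracle that returns $f(x)$ exactly.
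\end{definition}

Two values determine a comparison, so $\Qv\le2\Qc$. Computation between queries is not counted.

We write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, and $G$ for a standard Gaussian vector in $\R^d$. The Gaussian width of a set $S$ is $w(S)=\E\sup_{v\in S}\ip Gv$. A \emph{gauge} is a finite, nonnegative, convex, positively homogeneous function. When $0$ is interior to $K$, we put
\[
h(v)=\max_{y\in K}\ip vy,\qquad K^\circ=\{v:h(v)\le1\},\qquad \|y\|_K=\min\{t\ge0:y\in tK\}.
\]
The log-Laplace transform of a probability measure $\mu$ is $\Lambda_\mu(\theta)=\log\int e^{\ip\theta y}\,d\mu(y)$. We call $\mu$ \emph{isotropic} if it has mean $0$ and covariance $I$. Two logarithmic parameters recur:
\[
L=10+\log d,\qquad \ell=\lceil C_0\log(d/\varepsilon)\rceil\ge L .
\]
Here $C_0$ is a large universal constant that is fixed last. The letters $c,C$ denote positive universal constants that do not depend on $C_0$ and may change from line to line. A quantity is \emph{negligible} if it is at most $C(d\ell/\varepsilon)^Ce^{-c\ell}$. It remains negligible after multiplication by a fixed power of $d\ell/\varepsilon$, and a large $C_0$ makes it smaller than any given constant. The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides powers of $\log(d/\varepsilon)$.

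\subsection{Prior work}

For general bodies, the best bounds we know of are the $\tilde O(d^2)$ of Protasov \cite{Protasov} and of Lee, Sidford and Vempala \cite{LSV}. For $1$-Lipschitz functions on the Euclidean ball, two-point estimators need only $O(d/\varepsilon^2)$ values \cite{Duchi,Shamir}. That case was settled in 2026. Kerger \cite{Kerger} proved a nearly quadratic deterministic lower bound, and Zhang, Zhang, Qi and Lin \cite{ZZQL} proved a randomized lower bound of $\tilde\Omega(\min\{d/\varepsilon^2,d^2\})$. Dorn et al.\ \cite{Dorn} transferred the latter to other geometries through linear images. They obtain matching bounds for Euclidean-Lipschitz functions on $\ell_p$ balls with $p\le2$, and they record a gap for general norms. Two difficulties remain:
\begin{enumerate}
\item The $O(d/\varepsilon^2)$ bound deteriorates with the geometry. For functions that are $1$-Lipschitz in $\ell_\infty$ on the cube $[-1,1]^d$, converting norms gives $O(d^2/\varepsilon^2)$.
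\item The methods that work in every geometry spend about $d$ queries on each of about $d$ cuts.
\end{enumerate}

Comparison-based methods for smooth objectives include coordinate descent \cite{JNR}, an ellipsoid method \cite{KNT}, optimal estimation of the normalized gradient \cite{Tao}, and an accelerated method \cite{RM}. Compressed sensing has been applied under explicit compressibility assumptions, both to comparisons \cite{SCOBO} and to values \cite{ZORO,GM}. Axelrod, Liu and Sidford \cite{ALS} obtained a nearly linear query bound for approximate submodular minimization, using sparse unbiased gradient estimates that are specific to that problem.

\subsection{Why is no compressibility assumption needed?}\label{sec:why}

We give the idea informally. Let $\mu$ be a log-concave measure on $K$ that represents our current belief about the minimizer, and choose coordinates in which $\mu$ is isotropic. Since $0\le f\le1$, a subgradient $g$ at the origin lies in $K^\circ$. A theorem of Bizeul and Klartag \cite{BK} implies that $w(K^\circ)=O(\log d)$. Hence $k$ random measurements determine $g$ up to a Euclidean error of $\tilde O(1/\sqrt k)$.

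The correction obtained by passing from $k$ to $2k$ measurements costs about $k$ queries and has squared norm $\tilde O(1/k)$. Suppose we compute it only with probability $1/k$, and then give it weight $k$. Its expected cost and its second moment both become $\tilde O(1)$. Summing over dyadic $k$ gives a nearly unbiased estimator with cost $\tilde O(1)$ and second moment $\tilde O(1)$. In contrast, an estimator based on one random direction has second moment of order $d|g|^2$.

There are two obstacles. First, comparisons do not reveal the scale of $g$, so the sampling probabilities must be learned from the data. Second, the rare corrections have norm about $\sqrt k$, whereas $\Lambda_\mu$ is in general quadratically bounded only on a ball of constant radius. We will arrange that the corrections point in directions where the quadratic bound persists.

\subsection{Our contributions}

\begin{theorem*}[Main results, informally stated]
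For every convex body $K\subset\R^d$, every $\varepsilon\le1/32$ and every fixed $\delta_0$,
\[
\Qc(K,\varepsilon,\delta_0)=\tilde\Theta\big(\min\{d/\varepsilon^2,\ d^2\}\big).
\]
The same holds for $\Qv(K,\varepsilon)$ when $d\ge C$ and $\varepsilon\le cL^{-4}$. The hidden factors do not depend on $K$.
\end{theorem*}

The precise statements are Theorems~\ref{thm:upper} and~\ref{thm:lower} and Remark~\ref{rem:fano}. At fixed accuracy, the bound for general convex bodies drops from quadratic to nearly linear in $d$.

The same rates hold for $1$-Lipschitz convex functions on the unit ball of any norm (Remark~\ref{rem:norm}). This closes the nonsmooth gap of \cite{Dorn} when the domain is a ball of the norm in question. First-order complexity behaves quite differently: at small fixed accuracy it is $O(1)$ for $\ell_2$ and $\Theta(d)$ for $\ell_\infty$ \cite{NY,BGP}. In particular, on the cube and at small fixed accuracy, one noisy bit per query is as useful as a whole subgradient, up to logarithmic factors.

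These are results about query complexity. We do not claim a polynomial running time, and we have not tried to reduce the powers of the logarithms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Compressed sensing and Gaussian width}

Gaussian width is the standard measure of how many measurements a structured signal requires; see, e.g., \cite{PV}. We use this principle in the following form.

\begin{theorem}[\cite{LMPV}]\label{thm:dev}
Let $S\subset\R^d$ be bounded with $0\in S$, and let $\Gamma$ be an $n\times d$ standard Gaussian matrix. With probability at least $1-2e^{-t^2}$,
\[
\sup_{v\in S}\big||\Gamma v|-\sqrt n\,|v|\big|\le C\Big(w(S)+t\sup_{v\in S}|v|\Big).
\]
\end{theorem}

For a gauge $\varphi$ and a unit vector $v$, Jensen's inequality gives $\E\varphi(G)\ge\E\varphi(\ip Gv v)\ge\varphi(v)/\sqrt{2\pi}$. Combining this with Gaussian concentration, we have for all $v\in\R^d$ and $t\ge1$
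\begin{equation}\label{eq:gauss}
\varphi(v)\le C|v|\,\E\varphi(G),\qquad \PP\big[\varphi(G)>Ct\,\E\varphi(G)\big]\le e^{-t^2}.
\end{equation}

\subsection{Log-concave measures}

\begin{theorem}\label{thm:facts}
Let $X\sim\mu$ be isotropic and log-concave in $\R^d$, where $d\ge1$.
\begin{enumerate}[(a)]
\item \textup{(Standard; see \cite{LV}.)} Every closed halfspace containing $0$ has measure at least $1/e$. The support of $\mu$ contains $B/e$. Moreover, $\Lambda_\mu(\theta)\le C|\theta|^2$ for $|\theta|\le c$.
\item \textup{(Klartag's Poincar\'e inequality \cite{Klartag}; see \cite[Section 2]{BK} for this consequence.)} For every unit vector $v$, $\|\E[\ip XvXX^\top]\|_{\mathrm{HS}}^2\le CL$.
\item \textup{(Klartag and Lehec \cite{KL}.)} The density of $\mu$ is at most $C^d$.
\item \textup{(Eldan and Lehec \cite{EL}; Bizeul and Klartag \cite{BK}.)} For every gauge $\varphi$,
\[
(CL)^{-1}\E\varphi(G)\le\E\varphi(X)\le CL\,\E\varphi(G).
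\]
\item \textup{(E.~Milman \cite{Milman}; see also \cite{BK}.)} If $\mu$ is uniform on a convex body $K$, then $w(K)\le CdL^2$.
\end{enumerate}
\end{theorem}

We call $(K,\mu)$ an \emph{isotropic pair} if $\mu$ is an isotropic log-concave measure whose support is the convex body $K$. In that case $\|X\|_K\le1$, so (a) and (d) give
\begin{equation}\label{eq:width}
B/e\subset K,\qquad h(v)\ge|v|/e,\qquad w(K^\circ)=\E\|G\|_K\le CL .
\end{equation}

The next proposition handles the second obstacle of Section~\ref{sec:why}. It is proved in Appendix~\ref{app:norm}. For a product of exponential distributions, a multiple of the $\ell_\infty$ norm has both properties.

\begin{proposition}\label{prop:norm}
For every isotropic pair $(K,\mu)$ there is a norm $\|\cdot\|_\mu$ on $\R^d$ such that
\[
\E\|G\|_\mu\le CL^4,\qquad\text{and}\qquad \Lambda_\mu(\theta)\le CL^6|\theta|^2\quad\text{whenever }\|\theta\|_\mu\le1 .
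\]
\end{proposition}

\section{A multilevel gradient estimator}\label{sec:est}

In this section the oracle is exact, $f\in\calF(K)$, and $(K,\mu)$ is an isotropic pair with
\[
K\subset RB,\qquad R:=d^2\ell^2/\varepsilon .
\]
We estimate the gradient at a random point $x$, drawn uniformly from $[-s,s]^d$ with $s=\varepsilon/(16\sqrt d)$. Almost surely $g=\nabla f(x)$ exists. Put
\[
\xi=e^{-\ell},\qquad\tau=e^{-2\ell},\qquad r=e^{-3\ell}.
\]
A \emph{sign query} in a direction $v\ne0$ is the comparison $\calC_f(x,x+rv/|v|)$.

\subsection{From comparisons to linear measurements}

The second part of the following lemma uses an idea of \cite{LSV}: a convex function is almost linear near a random point.

\begin{lemma}\label{lem:sign}
\begin{enumerate}[(i)]
\item If $x$ is not $\varepsilon$-optimal, then $|g|\ge\varepsilon/(4R)$ and
\begin{equation}\label{eq:margin}
\ip gy\le-\frac\varepsilon8\,h(g)\qquad\text{for all $y\in K$ with $f(y)\le f^\star+\varepsilon/2$.}
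\end{equation}
\item Except with negligible probability, either $x$ is $\varepsilon$-optimal or
\begin{equation}\label{eq:sign}
\text{every sign query with $|\ip gv|>\tau|g||v|$ returns $\sign\ip gv$.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B/e\subset K$ and $0\le f\le1$, a subgradient $g'$ at a point of $B/10$ satisfies $|g'|(1/e-1/10)\le1$. So $f$ is $4$-Lipschitz on $B/10$. As $|x|\le\varepsilon/16$, we get $|\ip gx|\le\varepsilon/4$.

\textbf{Part (i).} By convexity, $h(g)\le1+\ip gx\le2$. For $y$ as in \eqref{eq:margin},
\[
\ip gy\le f(y)-f(x)+\ip gx\le-\varepsilon/4 .
\]
Both claims follow, the first because $|y|\le R$.

\textbf{Part (ii).} Let $b=r\sqrt d$. The function $v\mapsto f(x+v)-f(x)-\ip gv$ is convex and nonnegative, and $rB\subset\conv\{\pm be_i\}$. On $rB$ it is therefore at most
\[
\Delta(x)=\sum_{i=1}^d\big[f(x+be_i)+f(x-be_i)-2f(x)\big].
\]
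For a $4$-Lipschitz function $\phi$ of one variable,
\[
\int_{-s}^s[\phi(t+b)+\phi(t-b)-2\phi(t)]\,dt=\Big(\int_{s-b}^{s}-\int_{-s-b}^{-s}\Big)[\phi(t+b)-\phi(t)]\,dt\le8b^2 .
\]
Hence $\E\Delta(x)\le4d^2r^2/s$. Since $r/\tau=e^{-\ell}$, Markov's inequality gives $\Delta(x)\le r\tau\varepsilon/(4R)$ except with negligible probability. If $x$ is not $\varepsilon$-optimal, this bound is at most $r\tau|g|$, and \eqref{eq:sign} follows.
\end{proof}

Next we recover ratios of directional derivatives by bisection, as in \cite{Tao}.

\begin{lemma}[Calibration]\label{lem:cal}
Suppose that $g\neq0$ and \eqref{eq:sign} holds. There is a procedure using at most $\ell$ comparisons that, except with negligible probability, fixes a positive multiple $u$ of $g$ with $1/\ell\le|u|\le1$ and the following property. For any $v$, one can compute $\ip uv$ with error at most $\xi|v|$ using $2\ell$ further comparisons.
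\end{lemma}

\begin{proof}
Draw standard Gaussian vectors $v_1,\dots,v_\ell$. Except with negligible probability, all have norm at most $d\ell$ and $2|g|\le\max_i\ip g{v_i}\le\ell|g|$. Scan the list for the largest $\ip g{v_i}$, using sign queries in the directions $v_i-v_j$. Each step loses at most $2d\ell\tau|g|$, so the winner $v_0$ satisfies $|g|\le\ip g{v_0}\le\ell|g|$. Set $u=g/\ip g{v_0}$.

Let $|v|=1$ and $|a|\le1$. A sign query in the direction $v-av_0$ returns the sign of $\ip uv-a$, unless this number is at most $\tau(1+d\ell)$ in absolute value. (If $v=av_0$, either answer will do.) So $2\ell$ bisection steps on $[-1,1]$ locate $\ip uv$ to within $2\cdot4^{-\ell}+\tau(1+d\ell)\le\xi$.
\end{proof}

We call one such computation a \emph{measurement} of $u$. Inequality \eqref{eq:margin} is homogeneous in $g$, so it also holds for $u$. By \eqref{eq:width},
\begin{equation}\label{eq:hlow}
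h(u)\ge1/(e\ell).
\end{equation}
The value of $h(u)$ is unknown and may be large. This will do no harm, because the cost of a step, its second moment and its progress will all scale linearly with $h(u)$.

\subsection{Reconstruction at a single level}

\begin{lemma}\label{lem:level}
Let $1\le k<2d$ be an integer. From $2\ell k$ measurements of $u$ one can compute a closed set $\calS$ and a number $q>0$ such that $\calS$ has Euclidean diameter at most $2q\sqrt k$ and $\|\cdot\|_\mu$-diameter at most $2\ell^5q$. Except with negligible probability,
\[
u\in\calS\qquad\text{and}\qquad qk\le\ell^2h(u).
\]
\end{lemma}

\begin{proof}
Let $n=\ell k$. We discard events of negligible probability as we go. In particular, we assume that every Gaussian vector drawn has norm at most $d\ell$.

\textbf{Step 1.} Measure $u$ along independent standard Gaussian vectors $G_1,\dots,G_n$, obtaining $y_1,\dots,y_n$. Let $u'$ solve the convex program
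\[
\operatorname*{minimize}_v\ h(v)\quad\text{subject to}\quad|\ip v{G_i}-y_i|\le\xi|G_i|\quad(i=1,\dots,n).
\]
Since $u$ is feasible, $h(u')\le h(u)$. So the residual $z=u-u'$ lies in $h(u)(K^\circ-K^\circ)$, and $|\ip z{G_i}|\le2\xi d\ell$ for all $i$. By \eqref{eq:width}, the set $K^\circ-K^\circ$ has width at most $CL$ and radius at most $2e$. Theorem~\ref{thm:dev} with $t=\sqrt\ell$ gives
\begin{equation}\label{eq:resid}
|z|\le2\xi d\ell+C\sqrt{\ell/k}\;h(u).
\end{equation}

\textbf{Step 2.} Measure $u$ along fresh Gaussian vectors $G_1',\dots,G'_n$ and subtract $\ip{u'}{G_i'}$. This gives numbers $y_i'$ with $|y'_i-\ip z{G'_i}|\le\xi d\ell$. Define
\[
\rho=\frac{2|y'|}{\sqrt n}+\frac1d,\qquad \tilde z=\frac1n\sum_{i=1}^ny_i'G_i',\qquad q=\frac\rho{\sqrt k},
\]
\[
\calS=\big\{v:\ |v-u'|\le\rho,\ \ \|v-u'-\tilde z\|_\mu\le\ell^5q\big\}.
\]
The diameter bounds hold by construction.

Write $z=|z|\bar z$ with $|\bar z|=1$, and let $\gamma_i=\ip{\bar z}{G'_i}$. By $\chi^2$ concentration we may assume that $\big||\gamma|^2/n-1\big|\le\frac12\sqrt{\ell/n}=1/(2\sqrt k)$. It follows that $|z|\le\rho\le4|z|+2/d$. By \eqref{eq:resid}, \eqref{eq:hlow} and $\sqrt k\le d$, we get $\rho\le\ell^2h(u)/\sqrt k$. This is the bound on $qk$.

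It remains to show that $\|z-\tilde z\|_\mu\le\ell^5q$. We have
\[
\frac1n\sum_{i=1}^n\ip z{G_i'}G_i'-z=\Big(\frac{|\gamma|^2}n-1\Big)z+\frac{|z||\gamma|}n\,G^\perp,
\]
where $G^\perp$ is a standard Gaussian vector in $\bar z^\perp$. Jensen's inequality gives $\E\|G^\perp\|_\mu\le\E\|G\|_\mu\le CL^4$. By \eqref{eq:gauss}, $\|z\|_\mu\le CL^4|z|$, and we may assume that $\|G^\perp\|_\mu\le C\sqrt\ell L^4$. So the displayed vector has $\|\cdot\|_\mu$-norm at most $CL^4|z|/\sqrt k\le CL^4q$. The measurement errors add a negligible amount, while $q\ge d^{-2}$. Hence $u\in\calS$.
\end{proof}

\subsection{Combining the levels}

Algorithm~\ref{alg:est} combines these reconstructions in a randomly truncated telescoping sum, a device from unbiased multilevel Monte Carlo \cite{RG}. If one of its prescribed choices is impossible, it returns $0$.

\begin{algorithm}[ht]
\caption{MultiGradEst}\label{alg:est}
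\begin{algorithmic}[1]
\STATE \textbf{Inputs:} an isotropic pair $(K,\mu)$ and the point $x$
\STATE Calibrate as in Lemma~\ref{lem:cal}, and draw $U$ uniformly from $[0,1]$
\STATE $J\gets\lceil\log_2d\rceil$,\quad $\calS_0\gets B$,\quad $q_0\gets1$,\quad $u_0\gets0$,\quad $\hat u\gets0$
\FOR{$j=0,\dots,J$, as long as $U\le q_j$}
\IF{$j<J$}
\STATE Obtain $(\calS,q)$ from Lemma~\ref{lem:level} with $k=2^{j+1}$, and set $q_{j+1}\gets\min\{q_j,q\}$
\ELSE
\STATE Measure all $d$ coordinates of $u$, obtaining $y$, and set $\calS\gets y+[-\xi,\xi]^d$
\ENDIF
\STATE Set $\calS_{j+1}\gets\calS_j\cap\calS$ and choose $u_{j+1}\in\calS_{j+1}$
\STATE $\hat u\gets\hat u+(u_{j+1}-u_j)/q_j$
\ENDFOR
\STATE \textbf{Output:} $\hat u$
\end{algorithmic}
\end{algorithm}

By the \emph{complete run} we mean the execution obtained with $U=0$. It is independent of $U$, and the actual execution is an initial segment of it. Write $\E_U$ for the expectation over $U$, with $x$ and the complete run held fixed.

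\begin{theorem}\label{thm:est}
There is an exceptional event of negligible probability, determined by $x$ and the complete run, outside which the following holds. Either $x$ is $\varepsilon$-optimal, or $u$ satisfies \eqref{eq:margin} and \eqref{eq:hlow} and
\[
|\E_U\hat u-u|\le2\sqrt d\,\xi,\qquad\|\hat u\|_\mu\le2\ell^6,\qquad\E_U|\hat u|^2\le4\ell^4h(u),\qquad\E_U\,n\le9\ell^5h(u).
\]
Here $n$ is the number of comparisons used, and the second bound holds for every $U$.
\end{theorem}

\begin{proof}
The exceptional event is that Lemma~\ref{lem:sign}(ii) fails, or that $x$ is not $\varepsilon$-optimal and Lemma~\ref{lem:cal} or one of the $J$ applications of Lemma~\ref{lem:level} fails. Suppose that it does not occur and that $x$ is not $\varepsilon$-optimal. Then $u\in\calS_j$ for all $j$. By \eqref{eq:gauss} and \eqref{eq:hlow}, the pair $(\calS_0,q_0)$ satisfies the conclusions of Lemma~\ref{lem:level} with $k=1$.

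Fix $j\le J$. Both $u_j$ and $u_{j+1}$ lie in $\calS_j$. In particular, they lie in the set produced at the level that attains the minimum defining $q_j$, and that level has $k\le2^j$. Also, $q_j$ is at most the value of $q$ produced for $k=2^j$. Therefore
\[
|u_{j+1}-u_j|^2\le4q_j^2\,2^j,\qquad\|u_{j+1}-u_j\|_\mu\le2\ell^5q_j,\qquad q_j2^j\le\ell^2h(u).
\]
The $q_j$ are nonincreasing and at most $1$, so pass $j$ of the loop is executed with probability exactly $q_j$. Hence $\E_U\hat u=u_{J+1}$, which is within $2\sqrt d\,\xi$ of $u$. Since $J+1\le\ell$, the triangle inequality gives $\|\hat u\|_\mu\le2\ell^6$. By Cauchy--Schwarz,
\[
\E_U|\hat u|^2\le\ell\sum_{j=0}^J\frac{|u_{j+1}-u_j|^2}{q_j}\le4\ell\sum_{j=0}^Jq_j2^j\le4\ell^4h(u).
\]
Finally, pass $j$ uses at most $8\ell^22^j$ comparisons, so $\E_Un\le\ell+8\ell^5h(u)\le9\ell^5h(u)$.
\end{proof}

\section{Exponential weights in isotropic coordinates}\label{sec:ew}

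Now let $K$ be any convex body. Our descent scheme is continuous exponential weights, that is, mirror descent with the entropic barrier \cite{BE}. For $\theta\in\R^d$, consider the probability measure on $K$ with density proportional to $e^{\ip\theta y}$. Let $m_\theta$ and $\Sigma_\theta$ be its mean and covariance, and put
\[
W_\theta(y)=\Sigma_\theta^{-1/2}(y-m_\theta).
\]
The images of $K$ and of this measure under $W_\theta$ form an isotropic pair $(K_\theta,\mu_\theta)$.

Let $x^\star$ minimize $f$, let $Y$ be uniform on $K$, and let $\bar y=\E Y$. The point $y^\star=(1-\varepsilon/2)x^\star+(\varepsilon/2)\bar y$ satisfies $f(y^\star)\le f^\star+\varepsilon/2$. We measure progress by
\[
\Phi(\theta)=\log\E e^{\ip\theta{Y-y^\star}}+d\log(4/\varepsilon).
\]

\begin{lemma}\label{lem:pot}
For all $\theta,v\in\R^d$ we have $\Phi(\theta)\ge0$, and
\begin{gather}
\Phi(\theta-\Sigma_\theta^{-1/2}v)-\Phi(\theta)=\Lambda_{\mu_\theta}(-v)+\ip v{W_\theta(y^\star)},\label{eq:step}\\
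K_\theta\subset\big(8d+32(d+1)\Phi(\theta)/\varepsilon\big)B.\label{eq:radius}
\end{gather}
For $\theta=0$ we have $K_0\subset8dB$.
\end{lemma}

\begin{proof}
Identity \eqref{eq:step} follows from the definitions. Let $y_\theta$ maximize $\ip\theta\cdot$ over $K$, and let $M=\max_{y\in K}\ip\theta{y_\theta-y}$. Put $b=\varepsilon/4$. Jensen's inequality on the subset $(1-b)y_\theta+bK$ of $K$ gives
\[
\E e^{\ip\theta Y}\ge b^d\exp\ip\theta{(1-b)y_\theta+b\bar y}.
\]
Also, $\ip\theta{y^\star}\le\ip\theta{(1-2b)y_\theta+2b\bar y}$. Hence
\[
\Phi(\theta)\ge b\ip\theta{y_\theta-\bar y}\ge\frac{\varepsilon M}{4(d+1)}\ge0,
\]
where the second step uses Minkowski's inclusion $\bar y-K\subset d(K-\bar y)$.

It now suffices to show that $|y|\le8(d+M)$ for every nonzero $y\in K_\theta$. Let $v=y/|y|$ and $a=1/(2d+2M)$. By Chebyshev's inequality, the set $A=\{z\in K_\theta:\ip vz\ge-2\}$ has $\mu_\theta(A)\ge3/4$. The map $z\mapsto(1-a)z+ay$ sends $K_\theta$ into itself and lowers the log-density by at most $aM$. So the image of $A$ has measure at least $\frac34(1-a)^de^{-aM}\ge\frac38$. On this image $\ip v\cdot\ge a|y|-2$. Chebyshev's inequality then forces $a|y|\le4$.
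\end{proof}

\section{The proposed algorithm}\label{sec:alg}

\begin{algorithm}[ht]
\caption{Multilevel Entropic Comparison-Based Optimization (MECO)}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Inputs:} $K$ and $\varepsilon$
\STATE $\theta_0\gets0$,\quad $\eta\gets\varepsilon/\ell^{11}$,\quad $N\gets\lceil d\ell^{18}/\varepsilon^2\rceil$
\FOR{$t=0,1,\dots$, stopping as soon as $N$ comparisons have been used}
\STATE Draw $x$ uniformly from $[-s,s]^d$ and record $x_t=W_{\theta_t}^{-1}(x)$
\STATE $\hat u_t\gets\mathrm{MultiGradEst}(K_{\theta_t},\mu_{\theta_t},x)$, applied to $f\circ W_{\theta_t}^{-1}$
\STATE $\theta_{t+1}\gets\theta_t-\eta\,\Sigma_{\theta_t}^{-1/2}\hat u_t$
\ENDFOR
\STATE \textbf{Output:} the best recorded point, found with at most $N$ more comparisons
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
For every convex body $K\subset\R^d$, every $\varepsilon\in(0,1/2]$ and every $\delta_0\in(0,1/2]$,
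\[
\Qc(K,\varepsilon,\delta_0)\le\frac C{\delta_0^2}\min\Big\{\frac{d\,\ell^{19}}{\varepsilon^2},\ d^2\ell^3\Big\}.
\]
The first bound is attained by Algorithm~\ref{alg:main}, with each comparison decided by a majority vote.
\end{theorem}

\begin{proof}
We first assume that the oracle is exact.

\textbf{Part 1: the nearly linear bound.} Let the loop run without a budget. Let $\mathcal G_t$ be generated by all rounds before $t$, together with $x_t$ and the complete run of round $t$. It does not include the variable $U$ of round $t$. Let $T$ be the first round in which one of the following happens:
\begin{enumerate}[(A)]
\item $\Phi(\theta_t)>100\,\Phi(0)$;
\item $x_t$ is $\varepsilon$-optimal;
\item neither (A) nor (B) holds, and the exceptional event of Theorem~\ref{thm:est} occurs.
\end{enumerate}
Then $T$ is a stopping time. We have $\Phi(0)=d\log(4/\varepsilon)\le d\ell$. So, as long as (A) fails, \eqref{eq:radius} gives $K_{\theta_t}\subset RB$, and Section~\ref{sec:est} applies.

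Consider a round $t<T$, and let $u$ and $h$ refer to that round. By Theorem~\ref{thm:est}, $\|\eta\hat u_t\|_{\mu_{\theta_t}}\le1$. We combine \eqref{eq:step}, Proposition~\ref{prop:norm}, Theorem~\ref{thm:est} and \eqref{eq:margin} to obtain
\begin{align*}
\E[\Phi(\theta_{t+1})-\Phi(\theta_t)\mid\mathcal G_t]
&\le CL^6\eta^2\,\E_U|\hat u_t|^2+\eta\ip{\E_U\hat u_t}{W_{\theta_t}(y^\star)}\\
&\le C\ell^{10}\eta^2h(u)-\frac{\eta\varepsilon}8h(u)+2\eta\sqrt d\,\xi R\\
&\le-\frac{\eta\varepsilon}{16}h(u).
\end{align*}
The last step uses the choice of $\eta$, the bound \eqref{eq:hlow}, and the fact that $\sqrt d\,\xi R$ is negligible.

Let $n_t$ be the number of comparisons in round $t$, and let $a=\eta\varepsilon/(144\ell^5)$. Since $\E[n_t\mid\mathcal G_t]\le9\ell^5h(u)$ for $t<T$, the process
\[
\Phi(\theta_{t\wedge T})+a\sum_{i<t\wedge T}n_i
\]
is a nonnegative supermartingale starting at $\Phi(0)$. By the maximal inequality, with probability at least $0.99$ it never exceeds $100\,\Phi(0)$. On this event (A) does not stop the process, and
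\[
\sum_{i<T}n_i\le\frac{100\,\Phi(0)}a\le\frac{14400\,d\ell^{17}}{\varepsilon^2}<N .
\]
Every round uses at least one comparison, so $T<N$. The probability that (C) stops the process within $N$ rounds is negligible. Hence, with probability at least $0.98$, an $\varepsilon$-optimal point is recorded before the budget runs out. The output is then $\varepsilon$-optimal.

\textbf{Part 2: the quadratic bound.} Here we use the usual center of gravity method. Put $S=(1-\varepsilon/2)x^\star+(\varepsilon/2)K$. This set contains $x^\star$, and $f\le f^\star+\varepsilon/2$ on it. We maintain a convex body $K'$ with $S\subset K'\subset K$, starting from $K'=K$.

In each round, choose coordinates in which the uniform measure on $K'$ is isotropic. Then $K'\subset8dB$ by Lemma~\ref{lem:pot}. Draw and record $x$, calibrate, and measure all coordinates of $u$. This uses at most $3d\ell$ comparisons and gives a vector $\tilde u$. Except with negligible probability, either $x$ is $\varepsilon$-optimal or, by \eqref{eq:margin} and \eqref{eq:hlow},
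\[
\ip{\tilde u}y\le-\frac{\varepsilon}{8e\ell}+8d^{3/2}\xi<0\qquad\text{for all }y\in S .
\]
Replace $K'$ by $K'\cap\{y:\ip{\tilde u}y\le0\}$. In the second case this keeps $S$, and by Theorem~\ref{thm:facts}(a) it multiplies the volume by at most $1-1/e$. Since $S$ has volume $(\varepsilon/2)^d\operatorname{vol}(K)$, an $\varepsilon$-optimal point is recorded within $\lceil3d\log(2/\varepsilon)\rceil$ rounds. Output the best recorded point. The total cost is at most $Cd^2\ell^2$ comparisons.

\textbf{Part 3: noise.} Replace each comparison by the majority of $\lceil\ell/\delta_0^2\rceil$ repetitions. If the two function values differ, the Azuma--Hoeffding inequality shows that the majority is wrong with negligible probability. So, except with negligible probability, the run coincides with a run against the exact oracle that takes the same votes and corrects the wrong ones.
\end{proof}

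\section{A matching lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For $d\ge C$, every convex body $K\subset\R^d$ and every $0<\varepsilon\le cL^{-4}$,
\[
2\,\Qc(K,\varepsilon,\delta_0)\ge\Qv(K,\varepsilon)\ge c\min\Big\{\frac d{L^{10}\varepsilon^2},\ \frac{d^2}{L^3}\Big\}.
\]
\end{theorem}

As in \cite{Kerger,ZZQL}, the hard function is built from a maximum of linear forms. We place it in an arbitrary body by means of an exact penalty. The information bound that we need is a variant of the one in \cite{ZZQL}, with an extra logarithm. Appendix~\ref{app:info} gives a short proof.

\begin{lemma}\label{lem:info}
Let $a_1,\dots,a_k$ be independent standard Gaussian vectors in $\R^d$, where $k\le d$. Put $S=\sum_ia_i$ and $F(x)=\max_i\ip{a_i}x$. If a randomized algorithm evaluates $F$ at $N$ adaptively chosen points and outputs $v\in B$, then
\[
\E\ip Sv^2\le C(NL^2+k).
\]
\end{lemma}

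\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By affine invariance, assume that the uniform measure on $K$ is isotropic. Let $D=K-K$. The dual norm of $\|\cdot\|_D$ is $h(a)+h(-a)$. Let $1\le k\le d/(128L)$, and put $\lambda=CL$ and $\beta=CdL^3$ with $C$ large. With probability at least $0.9$, the following hold for all $i$:
\begin{equation}\label{eq:event}
h(a_i)+h(-a_i)\le\beta,\qquad\|{-S}/\sqrt k\|_K\le\lambda,\qquad|S|\le2\sqrt{dk},\qquad\ip{a_i}S\ge d/4 .
\end{equation}
The first follows from Theorem~\ref{thm:facts}(e), \eqref{eq:gauss} and a union bound. Since $-S/\sqrt k$ is standard Gaussian, the second follows from \eqref{eq:width} and Markov's inequality, and the third from $\chi^2$ concentration. For the fourth, $d/2\le|a_i|^2\le2d$ except with probability $2e^{-cd}$. Given such an $a_i$, we have $\ip{a_i}{S-a_i}<-d/4$ with probability at most $e^{-d/(64k)}\le d^{-2}$.

Let $\rho=2\sqrt d/\lambda$ and $K'=K\cap\rho B$. Define
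\[
f(x)=\frac13\Big(1+\frac{F(x)}\beta+\min_{y\in K'}\|x-y\|_D\Big).
\]
The last term is known in advance, so one value of $F$ gives one value of $f$. Assume \eqref{eq:event}. Then $F$ is $\beta$-Lipschitz for $\|\cdot\|_D$. As $F(0)=0$, $0\in K'$ and $K\subset D$, we have $f\in\calF(K)$. Moreover, moving any point to a $\|\cdot\|_D$-nearest point of $K'$ does not increase $f$. So we may assume that the algorithm outputs a point $\hat x\in K'$.

The point $-S/(\lambda\sqrt k)$ lies in $K'$, and $F$ is at most $-d/(4\lambda\sqrt k)$ there. Suppose that
\begin{equation}\label{eq:k}
3\beta\varepsilon\le\frac d{8\lambda\sqrt k}.
\end{equation}
Then any $\varepsilon$-optimal $\hat x\in K'$ satisfies $\ip S{\hat x}/k\le F(\hat x)\le-d/(8\lambda\sqrt k)$. For $v=\hat x/\rho\in B$ this reads $\ip Sv\le-\sqrt{dk}/16$. A successful algorithm achieves this with probability at least $0.9\cdot\frac23>\frac12$. If it uses $N$ values, Lemma~\ref{lem:info} gives $dk/512\le C(NL^2+k)$. For large $d$, it follows that $N\ge cdk/L^2$.

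Finally, take $k=\lfloor\min\{cL^{-8}\varepsilon^{-2},\,d/(128L)\}\rfloor$, with $c$ small enough for \eqref{eq:k}. The hypotheses on $d$ and $\varepsilon$ ensure that $k\ge1$.
\end{proof}

\begin{remark}[Larger $\varepsilon$, and noise]\label{rem:fano}
A packing argument in the style of \cite{JNR} gives $\Qc(K,\varepsilon,\delta_0)\ge cd\log(1/\varepsilon)/\delta_0^2$ for all $K$ and all $\varepsilon\le1/32$. Indeed, $\operatorname{vol}(D)\le4^d\operatorname{vol}(K)$ by \cite{RS}. So $K$ contains at least $(8\varepsilon)^{-d}$ points $z$ at mutual $\|\cdot\|_D$-distance greater than $2\varepsilon$. The functions $\|\cdot-z\|_D$ belong to $\calF(K)$ and have disjoint sets of $\varepsilon$-optimal points. An answer flipped with probability $1/2-\delta_0$ carries at most $4\delta_0^2$ nats, and Fano's inequality gives the claim. For comparisons, this covers the values of $d$ and $\varepsilon\le1/32$ left out of Theorem~\ref{thm:lower}. It also shows that the factor $\delta_0^{-2}$ in Theorem~\ref{thm:upper} is necessary at fixed accuracy.
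\end{remark}

\begin{remark}[Arbitrary norms]\label{rem:norm}
Let $K$ be the unit ball of a norm. A $1$-Lipschitz function varies by at most $2$ on $K$, and comparisons are unchanged by shifts and positive scalings. So Theorem~\ref{thm:upper} applies with $\varepsilon/2$. Conversely, the hard functions above are $\frac13$-Lipschitz for $\|\cdot\|_K$ in Theorem~\ref{thm:lower}, and $\frac12$-Lipschitz in Remark~\ref{rem:fano}. Hence all our bounds also hold for the class of $1$-Lipschitz convex functions.
\end{remark}

\section{Conclusion}\label{sec:concl}

Gradient compressibility was an assumption in \cite{SCOBO}. In isotropic coordinates it becomes a consequence of convexity and boundedness. This leads to a query complexity of $\tilde\Theta(\min\{d/\varepsilon^2,d^2\})$ on every convex body. Two questions remain open. The first is whether the nearly linear bound can be attained in polynomial time. The main obstacle is that our construction of the norm $\|\cdot\|_\mu$ is not efficient. The second is the optimal rate on a general body when comparisons become less reliable as the function values approach each other, which is the case $\kappa>1$ of \cite{JNR}.

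\begin{thebibliography}{99}\small
\bibitem{ALS} B.~Axelrod, Y.~P. Liu, and A.~Sidford. Near-optimal approximate discrete and continuous submodular function minimization. \emph{SODA}, 2020.
\bibitem{BK} P.~Bizeul and B.~Klartag. Distances between non-symmetric convex bodies: optimal bounds up to polylog. arXiv:2510.20511.
\bibitem{BGP} G.~Braun, C.~Guzm\'an, and S.~Pokutta. Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. \emph{IEEE Trans. Inform. Theory}, 2017.
\bibitem{BE} S.~Bubeck and R.~Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. \emph{COLT}, 2015.
\bibitem{SCOBO} H.~Cai, D.~McKenzie, W.~Yin, and Z.~Zhang. A one-bit, comparison-based gradient estimator. arXiv:2010.02479.
\bibitem{ZORO} H.~Cai, D.~McKenzie, W.~Yin, and Z.~Zhang. Zeroth-order regularized optimization (ZORO): approximately sparse gradients and adaptive sampling. arXiv:2003.13001.
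\bibitem{Dorn} Y.~Dorn, D.~Dvinskikh, T.~Loginov, O.~Osmanov, A.~Shestakov, N.~Tupitsa, and A.~Gasnikov. Lower bounds for gradient-free convex optimization and convex-concave saddle-point problems. arXiv:2610.00345.
\bibitem{Duchi} J.~Duchi, M.~Jordan, M.~Wainwright, and A.~Wibisono. Optimal rates for zero-order convex optimization: the power of two function evaluations. \emph{IEEE Trans. Inform. Theory}, 2015.
\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 2013.
\bibitem{EL} R.~Eldan and J.~Lehec. Bounding the norm of a log-concave vector via thin-shell estimates. \emph{Geometric Aspects of Functional Analysis}, 2014.
\bibitem{GM} G.~N. Grapiglia and D.~McKenzie. Fully adaptive zeroth-order method for minimizing functions with compressible gradients. arXiv:2501.11616.
\bibitem{JNR} K.~Jamieson, R.~Nowak, and B.~Recht. Query complexity of derivative-free optimization. \emph{NIPS}, 2012.
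\bibitem{KNT} M.~Karabag, C.~Neary, and U.~Topcu. Smooth convex optimization using sub-zeroth-order oracles. arXiv:2103.00667.
\bibitem{Kerger} P.~Kerger. Closing the oracle-complexity gap in derivative-free convex optimization: a near-quadratic lower bound from exact function values. arXiv:2607.13335.
\bibitem{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}, 2023.
\bibitem{KL} B.~Klartag and J.~Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.}, 2025.
\bibitem{LSV} Y.~T. Lee, A.~Sidford, and S.~Vempala. Efficient convex optimization with membership oracles. \emph{COLT}, 2018.
\bibitem{LMPV} C.~Liaw, A.~Mehrabian, Y.~Plan, and R.~Vershynin. A simple tool for bounding the deviation of random matrices on geometric sets. \emph{Geometric Aspects of Functional Analysis}, 2017.
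\bibitem{LV} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 2007.
\bibitem{MMP} S.~Mendelson, E.~Milman, and G.~Paouris. Generalized dual Sudakov minoration via dimension-reduction---a program. \emph{Studia Math.}, 2019.
\bibitem{Milman} E.~Milman. On the mean-width of isotropic convex bodies and their associated $L_p$-centroid bodies. \emph{Int. Math. Res. Not.}, 2015.
\bibitem{NY} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{PV} Y.~Plan and R.~Vershynin. Robust 1-bit compressed sensing and sparse logistic regression: a convex programming approach. \emph{IEEE Trans. Inform. Theory}, 2013.
\bibitem{Protasov} V.~Yu. Protasov. Algorithms for approximate calculation of the minimum of a convex function from its values. \emph{Math. Notes}, 1996.
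\bibitem{RG} C.-H. Rhee and P.~Glynn. Unbiased estimation with square root convergence for SDE models. \emph{Oper. Res.}, 2015.
\bibitem{RM} P.~Richt\'arik and A.~Mahran. Near-optimal smooth convex optimization with a comparison oracle. arXiv:2611.29533.
\bibitem{RS} C.~A. Rogers and G.~C. Shephard. The difference body of a convex body. \emph{Arch. Math.}, 1957.
\bibitem{Shamir} O.~Shamir. An optimal algorithm for bandit and zero-order convex optimization with two-point feedback. \emph{J. Mach. Learn. Res.}, 2017.
\bibitem{Tao} X.~Tao, C.~Zhang, H.~Wang, Y.~Zhang, and T.~Li. Gradient testing and estimation by comparisons. arXiv:2405.11454.
\bibitem{ZZQL} H.~Zhang, C.~Zhang, Z.~Qi, and Z.~Lin. Near-optimal lower bounds for randomized algorithms in exact value zeroth-order convex optimization. arXiv:2607.16558.
\end{thebibliography}

\appendix

\section{Additional proofs}\label{sec:app}

\subsection{Proofs for Section~\ref{sec:prelim}}\label{app:norm}

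Fix an isotropic pair $(K,\mu)$. Write $\KL(\nu)$ for the relative entropy of a probability measure $\nu$ with respect to $\mu$, and let
\[
Z_p=\Big\{\int y\,d\nu(y):\ \KL(\nu)\le p\Big\}.
\]
These sets are entropic versions of the centroid bodies, whose covering numbers are studied in \cite{MMP}. Mixing $\nu$ with $\mu$ shows that the sets $Z_p/p$ decrease as $p$ grows. We will use the Donsker--Varadhan inequality $\int\psi\,d\nu\le\KL(\nu)+\log\int e^\psi d\mu$. Applying it to linear functions, together with Theorem~\ref{thm:facts}(a), gives
\begin{equation}\label{eq:Zball}
Z_p\subset C(\sqrt p+p)B .
\end{equation}
We first approximate $Z_p$ by a polytope whose vertices are means of measures with small covariance. We then chain these polytopes across scales.

\begin{lemma}\label{lem:eig}
There is a universal constant $C_1$ with the following property. If $\nu$ is log-concave with $\KL(\nu)\le p$, and $\lambda_1\ge\dots\ge\lambda_d$ are the eigenvalues of $\Cov(\nu)$, then $\sqrt{\lambda_j}\le C_1(1+p/j)$ for all $j$.
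\end{lemma}

\begin{proof}
Project $\mu$ and $\nu$ onto the span of the top $j$ eigenvectors. This preserves log-concavity and does not increase relative entropy. Let $\phi$ be the density of the projection of $\mu$, which is isotropic. Let $H$ be the differential entropy of the projection of $\nu$. Theorem~\ref{thm:facts}(c), applied in dimension $j$ after an affine change of variables, gives $H\ge j\log(c\sqrt{\lambda_j})$.

By Jensen's inequality and the maximal entropy of the Gaussian, $-\log\phi(0)\le-\int\phi\log\phi\le Cj$. For $0<\beta<1$, log-concavity gives $\phi(\beta y)\ge\phi(y)^\beta\phi(0)^{1-\beta}$, so $\int\phi^\beta\le\beta^{-j}\phi(0)^{\beta-1}$. The projection of $\nu$ has nonnegative relative entropy with respect to the density $\phi^\beta/\int\phi^\beta$. Therefore
\[
H\le\beta\,\E_\nu[-\log\phi]+\log\int\phi^\beta\le\beta(p+H)+j\log(1/\beta)+Cj .
\]
Take $\beta=j/(p+2j)\le1/2$. Using $\beta\log(1/\beta)\le1-\beta$, we obtain $H\le j\log(2+p/j)+Cj$. Comparing the two bounds on $H$ proves the lemma.
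\end{proof}

The next lemma is the main step. Its perturbation, and the use of third moments to control it, come from stochastic localization \cite{Eldan}. Here they appear in a second-order optimality condition.

\begin{lemma}\label{lem:tame}
Let $A$ be a closed halfspace with $\mu(A)\ge e^{-m}$. There is a log-concave measure $\nu$ supported in $A$ with $\KL(\nu)\le(1+1/L)m$ and $\Cov(\nu)\preceq CL^4I$.
\end{lemma}

\begin{proof}
Let $\lambda_0=4C_1^2$. Fix a smooth function $\varphi$ on $[0,\infty)$ with $0\le\varphi(\lambda)\le\sqrt\lambda$ that vanishes on $[0,\lambda_0]$ and equals $\sqrt\lambda$ on $[2\lambda_0,\infty)$. Then $\varphi''(\lambda)\le C/\lambda^2$, and so
\begin{equation}\label{eq:divdiff}
\frac{\varphi'(a)-\varphi'(b)}{a-b}\le\frac C{ab}\qquad(a,b>0),
\end{equation}
where the quotient means $\varphi''(a)$ if $a=b$. Let $\gamma=1/(2C_1L^2)$, and minimize
\[
\mathcal J(\nu)=\KL(\nu)+\gamma\tr\varphi(\Cov(\nu))
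\]
over all log-concave probability measures on $K\cap A$, including degenerate ones. This set is weakly compact and $\mathcal J$ is lower semicontinuous, so a minimizer $\nu$ exists.

The measure $\mu(\,\cdot\mid A)$ is a competitor with relative entropy at most $m$. By Lemma~\ref{lem:eig}, each of its covariance eigenvalues $\lambda_j>\lambda_0$ satisfies $\sqrt{\lambda_j}\le2C_1m/j$. Hence
\[
\KL(\nu)\le\mathcal J(\nu)\le m+2\gamma C_1m\sum_{j=1}^d\frac1j\le(1+1/L)m .
\]
In particular $\nu$ has a density, and $\Sigma=\Cov(\nu)$ is invertible.

Let $X\sim\nu$ have mean $z$. Let $\lambda$ be the largest eigenvalue of $\Sigma$, with unit eigenvector $v$. We may assume that $\lambda\ge2\lambda_0$. Put $Y=\ip v{X-z}/\sqrt\lambda$. Since $Y$ is bounded, affine and centered, $\nu_t=(1+tY)\nu$ is a log-concave probability measure on $K\cap A$ for small $|t|$. A direct computation gives
\[
\frac{d^2}{dt^2}\Big|_{t=0}\KL(\nu_t)=\E Y^2=1,\qquad\Cov(\nu_t)=\Sigma+tH-t^2\lambda vv^\top,
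\]
where $H=\E[Y(X-z)(X-z)^\top]$. Work in an eigenbasis of $\Sigma$, with eigenvalues $\sigma_i$. The formula for the second derivative of a trace function and \eqref{eq:divdiff} yield
\begin{align*}
\frac{d^2}{dt^2}\Big|_{t=0}\tr\varphi(\Cov(\nu_t))
&=-2\lambda\varphi'(\lambda)+\sum_{i,j}\frac{\varphi'(\sigma_i)-\varphi'(\sigma_j)}{\sigma_i-\sigma_j}H_{ij}^2\\
&\le-\sqrt\lambda+C\|\Sigma^{-1/2}H\Sigma^{-1/2}\|_{\mathrm{HS}}^2 .
\end{align*}
The vector $\tilde X=\Sigma^{-1/2}(X-z)$ is isotropic and $Y=\ip v{\tilde X}$. So the last term is at most $CL$, by Theorem~\ref{thm:facts}(b). Minimality of $\nu$ now gives $0\le1+\gamma(CL-\sqrt\lambda)$. Hence $\sqrt\lambda\le CL^2$.
\end{proof}

From now on let $b=1+5/L\le3/2$.

\begin{lemma}\label{lem:poly}
For every $p\ge L^2$ there is a set $S\subset bZ_p$ of at most $e^{4p}$ points such that
\[
Z_p\subset\conv(S)+CL^3\sqrt p\,B .
\]
\end{lemma}

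\begin{proof}
Let $\mathcal T$ be the set of means of log-concave measures $\nu$ with $\KL(\nu)\le bp$ and $\Cov(\nu)\preceq CL^4I$, the constant being that of Lemma~\ref{lem:tame}. Then $\mathcal T\subset Z_{bp}\subset bZ_p$.

\textbf{Step 1: $Z_p$ lies in the closed convex hull of $\mathcal T$.} Let $z$ be the mean of a measure $\nu'$ with $\KL(\nu')\le p$, and let $\theta\ne0$. The function $\psi(t)=-\log\mu\{y:\ip\theta y\ge t\}$ is convex, because $\mu$ is log-concave. Under $\mu$, the variable $\psi(\ip\theta y)$ is standard exponential. Jensen's inequality and the Donsker--Varadhan inequality give
\[
(1-1/L)\,\psi(\ip\theta z)\le(1-1/L)\int\psi(\ip\theta y)\,d\nu'(y)\le p+\log L\le(1+1/L)p .
\]
Since $L\ge10$, the halfspace $\{y:\ip\theta y\ge\ip\theta z\}$ therefore has $\mu$-measure at least $e^{-(1+3/L)p}$. As $(1+1/L)(1+3/L)\le b$, Lemma~\ref{lem:tame} shows that this halfspace meets $\mathcal T$. This holds for every $\theta$, so the claim follows by separation.

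\textbf{Step 2: $\mathcal T$ has a small net.} Let $\rho=C_2L^3\sqrt p$ with $C_2$ a large constant, and let $n=\lfloor e^{4p}\rfloor$. Suppose that $z_1,\dots,z_n\in\mathcal T$ are at mutual distance greater than $\rho$, and let $\nu_1,\dots,\nu_n$ be the corresponding measures. Put $v_{ij}=(z_j-z_i)/|z_j-z_i|$. The sets
\[
V_i=\Big\{y:\ \max_{j\ne i}|\ip{y-z_i}{v_{ij}}|\le\rho/2\Big\}
\]
are pairwise disjoint. Apply Theorem~\ref{thm:facts}(d) to the isotropic image of $\nu_i$. It gives
\[
\int\max_{j\ne i}|\ip{y-z_i}{v_{ij}}|\,d\nu_i(y)\le CL\,\E\max_{j\ne i}|\ip G{\Cov(\nu_i)^{1/2}v_{ij}}|\le CL^3\sqrt p\le\rho/4 .
\]
So $\nu_i(V_i)\ge1/2$. Data processing gives $\KL(\nu_i)\ge\nu_i(V_i)\log(1/\mu(V_i))-\log2$, and hence $\mu(V_i)\ge e^{-3p}/4$. Thus $n\le4e^{3p}$, which is false since $p\ge100$.

It follows that a maximal $\rho$-separated subset $S$ of $\mathcal T$ has fewer than $n$ points. We have $\mathcal T\subset S+\rho B$, and Step~1 completes the proof.
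\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Let $p_j=2^jL^2$, and let $M$ be the least $j\ge0$ with $p_j\ge d$. Then $M\le2L$. For $0\le j\le M$, Lemma~\ref{lem:poly} gives sets $P_j\subset Z_{p_j}/p_j$ of at most $e^{4p_j}$ points such that
\begin{equation}\label{eq:chain}
Z_{p_j}/p_j\subset b\conv(P_j)+\alpha_jB,\qquad\alpha_j=CL^3/\sqrt{p_j}.
\end{equation}
By \eqref{eq:Zball}, every $P_j$ lies in $CB$. In particular, $w(P_0)\le C\sqrt{p_0}=CL$.

For $j\ge1$ we have $P_j\subset Z_{p_{j-1}}/p_{j-1}$. By \eqref{eq:chain}, each point of $P_j$ is the sum of a point of $b\conv(P_{j-1})$ and a remainder of norm at most $\alpha_{j-1}$. There are at most $e^{4p_j}$ remainders, so
\[
w(P_j)\le b\,w(P_{j-1})+\alpha_{j-1}\sqrt{8p_j}\le b\,w(P_{j-1})+CL^3 .
\]
Since $b^M\le e^{10}$, we conclude that $w(P_j)\le CL^4$ for all $j\le M$. Define the norm
\[
\|\theta\|_\mu=2b\max_{j\le M}\max_{y\in P_j}|\ip\theta y|+2\alpha_M|\theta| .
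\]
Each of the $2(M+1)$ functions $G\mapsto\max_{y\in P_j}\ip{\pm G}y$ is $C$-Lipschitz and has mean at most $CL^4$. Also, $\alpha_M\sqrt d\le CL^3$. Gaussian concentration therefore gives $\E\|G\|_\mu\le CL^4$.

Now let $\|\theta\|_\mu\le1$. Consider the tilted measure proportional to $e^{\ip\theta y}d\mu(y)$, and let $z$ and $p$ be its mean and relative entropy. Then $z\in Z_p$ and $\Lambda_\mu(\theta)=\ip\theta z-p$. We claim that
\[
\ip\theta z\le p/2+CL^3\sqrt p\,|\theta| .
\]
If $p<p_0$, this follows from \eqref{eq:Zball}. If $p_j\le p<2p_j$ for some $j<M$, then $z/p\in Z_{p_j}/p_j$, and it follows from \eqref{eq:chain}. If $p\ge p_M$, then \eqref{eq:chain} with $j=M$ gives $\ip\theta z\le p\|\theta\|_\mu/2$. This proves the claim, and so
\[
\Lambda_\mu(\theta)\le CL^3\sqrt p\,|\theta|-p/2\le CL^6|\theta|^2. \qedhere
\]
\end{proof}

\subsection{Proofs for Section~\ref{sec:lower}}\label{app:info}

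Following \cite{ZZQL}, we bound the posterior means of the hidden vectors. We do so by simulating the oracle with a communication protocol.

\begin{proof}[Proof of Lemma~\ref{lem:info}]
Give $a_i$ to player $i$. To answer a query $x_t$, the players speak in a fresh, uniformly random order. If $\ip{a_i}{x_t}$ strictly exceeds all values already announced for this query, player $i$ announces the bit $1$ together with this value. Otherwise the player announces the bit $0$. The largest announced value is $F(x_t)$, and it is passed to the algorithm.

Let $\Pi$ consist of the algorithm's random seed, the orders and all messages. Let $n_i$ be the number of values announced by player $i$. The $j$th speaker announces a value with probability at most $1/j$, so $\sum_i\E n_i\le NL$. Each message depends only on the past and on one player's vector. By induction over the messages, $a_1,\dots,a_k$ are conditionally independent given $\Pi$.

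We claim that for every function $v_i=v_i(\Pi)$ with values in $B$,
\begin{equation}\label{eq:player}
\E\ip{a_i}{v_i}^2\le4\big(\log(\sqrt2\,k)\,\E n_i+N/k+1\big).
\end{equation}
Fix the seed, the orders and all vectors other than $a_i$. For $\sigma\in\{0,1\}^N$, consider the run in which player $i$ is forced to send the bits $\sigma$, announcing the true value whenever $\sigma_t=1$. We extend the protocol and $v_i$ arbitrarily to inconsistent transcripts. Let $v^\sigma$ be the value of $v_i$ in this run, and let $|\sigma|$ be the number of ones in $\sigma$.

The vector $v^\sigma$ depends on $a_i$ only through $|\sigma|$ adaptively chosen linear measurements. Orthonormalize their directions, followed by $v^\sigma$. The successive coordinates of $a_i$ in this basis are independent standard Gaussians, so $\ip{a_i}{v^\sigma}^2$ is dominated by a $\chi^2$ variable with $|\sigma|+1$ degrees of freedom. Hence $\E\exp(\ip{a_i}{v^\sigma}^2/4)\le2^{(|\sigma|+1)/2}$. It follows that
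\[
Z=\sum_\sigma(\sqrt2\,k)^{-|\sigma|}\exp\big(\ip{a_i}{v^\sigma}^2/4\big)\qquad\text{satisfies}\qquad\E Z\le\sqrt2\,(1+1/k)^N .
\]
The actual run is one of the forced runs, so $\ip{a_i}{v_i}^2/4\le n_i\log(\sqrt2\,k)+\log Z$. Jensen's inequality now gives \eqref{eq:player}. Summing over $i$, we obtain
\begin{equation}\label{eq:sum}
\sum_i\E\ip{a_i}{v_i}^2\le V:=C(NL^2+k).
\end{equation}

Let $m_i=\E[a_i\mid\Pi]$. Taking $v_i=m_i/|m_i|$ in \eqref{eq:sum}, with $v_i=0$ if $m_i=0$, gives $\sum_i\E|m_i|^2\le V$. By conditional independence, $\E\ip{m_i}{m_j}=\E\ip{a_i}{a_j}=0$ for $i\ne j$. Hence $\E|\sum_im_i|^2\le V$. Using conditional independence once more, and then \eqref{eq:sum} with $v_i=v$, we conclude that
\[
\E\ip Sv^2=\E\Big\langle\sum_im_i,\,v\Big\rangle^2+\sum_i\E\Var\big(\ip{a_i}v\mid\Pi\big)\le2V. \qedhere
\]
\end{proof}

\end{document}
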